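\documentclass{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}

\def\HH{{\mathbb H}^2}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\U{{\mathcal U}}
\def\V{{\mathcal V}}
\def\N{{\mathcal N}}
\DeclareMathOperator{\htt}{ht}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Degrees of almost isometric covers of cusped surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ and $R$ be hyperbolic surfaces of finite area with cusps. We prove that they have $(1+\epsilon)$-bilipschitz covers of degree at most $\epsilon^{-C}$. The covers are glued from ideal triangles so that the shear cocycle is small on every horocyclic arc, even where its variation is large. We also prove that the exponent $C$ cannot be chosen independently of $S$ and $R$, because residual eigenvalues of the Laplacian force lower bounds on the degree.
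\end{abstract}

\maketitle

\section{Introduction}

Let $S=\Gamma\backslash\HH$ be an oriented hyperbolic surface of finite area with at least one cusp, or a {\it cusped surface} for short. All covers in this paper are finite, connected and unbranched, and all homeomorphisms preserve orientation. Given cusped surfaces $S$ and $R$, denote by $n(S,R,\epsilon)$ the least $n$ such that $S$ and $R$ have covers of degree at most $n$ related by a $(1+\epsilon)$-quasiconformal homeomorphism (or $\infty$ if there is none). Our subject is the growth of this number as $\epsilon\to0$. The main result bounds it by a power of $1/\epsilon$. A second result shows that the power has to depend on the surfaces.

\subsection{Covers at small Teichm\"uller distance}
Ehrenpreis \cite{Ehr} conjectured that two Riemann surfaces have covers which are arbitrarily close in moduli space. Kahn and Markovi\'c \cite{KM2} proved this for closed surfaces, and Luo \cite{Luo} has recently bounded the degrees.

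\vskip .2 cm
\noindent{\bf Theorem} (Luo). {\it Any two closed hyperbolic surfaces have covers of degree at most $\epsilon^{-k}$ at Teichm\"uller distance less than $\epsilon$, where $k$ depends on the surfaces.}
\vskip .2 cm

For cusped surfaces, Kahn and Markovi\'c \cite{KM1} constructed covers that are close in the normalized Weil--Petersson metric. They point out that this does not give closeness in the Teichm\"uller metric. They also state two expectations about their covers: the degree should be polynomial in $1/\epsilon$, and the degree of the polynomial should not depend on the surfaces. We know of no published bound on $n(S,R,\epsilon)$ for general cusped surfaces. We show that in the Teichm\"uller metric the first expectation is true and the second is false.

\subsection{Shear cocycles and pinched triangulations}
The shears of an ideal triangulation form a finitely additive transverse cocycle (cf. Bonahon \cite{Bon}). If they all vanish, the surface covers the modular orbifold $PSL_2(\Z)\backslash\HH$.

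A related idea appears in \v Sari\'c's work on bending \cite{Sa1}. A finitely additive cocycle may have unbounded variation and still produce a small deformation. The reason is that each gap of a transversal contributes only its length times the value of the cocycle on the arc leading to it. Thus one has to control partial sums, and not variation.

A similar cancellation occurs for triangulations whose edges have $\lambda$-lengths in $[e^{-\epsilon},e^{\epsilon}]$. The shears along a horocycle then telescope, and every partial sum is $O(\epsilon)$. So each edge can be perturbed by an amount of order $\epsilon$, independently of the others, although a fan may contain a large power of $1/\epsilon$ edges. This freedom is what we use to construct the covers. That pinched $\lambda$-lengths give quasiconformal maps goes back to Penner and Sullivan \cite{Pen}; see also \cite[\S2]{KM1} and \cite{Sa2}.

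\subsection{The main results}

\begin{theorem}\label{thm:main}
For every cusped surface $S$ there is $C>0$ with the following property. For all small $\epsilon>0$, some cover of $S$ of degree at most $\epsilon^{-C}$ has an ideal triangulation and a horocycle at each cusp for which all $\lambda$-lengths lie in $[e^{-\epsilon},e^{\epsilon}]$.
\end{theorem}

\begin{corollary}\label{cor:main}
For any cusped surfaces $S$ and $R$ there is $C>0$ such that, for all small $\epsilon>0$, they have $(1+\epsilon)$-bilipschitz covers of degree at most $\epsilon^{-C}$. In particular, after increasing $C$, we have $n(S,R,\epsilon)\leq\epsilon^{-C}$.
\end{corollary}

\begin{theorem}\label{thm:lower}
Let $R$ be the thrice punctured sphere and let $S$ have one cusp. Suppose that $S$ has an $L^2$ eigenfunction with eigenvalue $s(1-s)$, $1/2<s<1$, whose mean over some closed horocycle is not zero. Then there is $c>0$ such that, for all small $\epsilon$,
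$$
n(S,R,\epsilon)\geq c\,\big(\epsilon\log(1/\epsilon)\big)^{-1/(1-s)}.
$$
There are such surfaces of genus two with $s$ arbitrarily close to $1$.
\end{theorem}

\begin{remark}
The horocycles in Theorem \ref{thm:main} are not lifted from $S$; their heights vary from cusp to cusp. For decorations that are fixed in advance, the analogue of the Ehrenpreis conjecture fails (Penner and \v Sari\'c \cite{PS}).
\end{remark}

\begin{remark}
We do not determine the best exponent for a given pair. Theorem \ref{thm:lower} makes no claim about the Weil--Petersson metric.
\end{remark}

\subsection{Outline of the proof of the main theorem}
As in \cite{Bow} and \cite{KM1}, a cover is obtained from a positive integral solution of linear gluing equations. We need a positive cycle of pinched triangles of polynomial size (\S3).

The vertices are the standard horoballs of $S$, enlarged by large factors. They equidistribute, so a smooth weight on triangles gives an almost closed chain over the thick part. High in a cusp there is no equidistribution. There we take copies of the Farey tessellation and replace each Farey horoball by a nearby vertex.

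Every vertex has to be used exactly the right number of times. This requires the enlarged horoballs and the Farey horoballs to have the same distribution of sizes, including the largest sizes, where both distributions are discrete. We obtain this from the commutativity of convolution (\S5). The enlargement factors follow the sizes of the Farey horoballs, and the widths of the Farey tessellations follow the sizes of the horoballs of $S$.

The two chains fit together up to a small boundary over a compact part of $S$ (\S6). We fill this boundary at polynomial cost (\S4). The filling plays the role of the good pants homology of \cite{KM2}, and relation (\ref{eq:square}) below is the counterpart of their square lemma. Theorem \ref{thm:lower} is proved independently in \S7.

\section{Horoballs and ideal triangles}

In this section we fix notation, state the counting result that we need, and define chains of triangles. The constants $C$ and $c$, and all implied constants, depend only on $S$ and may change from line to line. We always assume that $\epsilon$ is small in terms of $S$.

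\vskip .2 cm

Let $G=PSL_2(\R)$ and $V=(\R^2\setminus\{0\})/\pm1$, and put $e_1=(1,0)$, $e_2=(0,1)$, $e_3=(1,1)$. A vector $u=(a,b)$ determines the horoball $\{\im z\geq|bz-a|^2\}$. If $b\neq0$, this horoball has base point $t=a/b$ and Euclidean diameter $D=b^{-2}$, and we write $u=(t,D)$. The $\lambda$-length $\lambda(u,u')=|\det(u,u')|$ and the Lebesgue measure are
$$
\lambda(u,u')=\frac{|t-t'|}{\sqrt{DD'}},\qquad du=\frac{dt\,dD}{2D^2}.
$$

We view a {\it frame} $g\in G$ as the horocycle of $ge_1$ with the {\it mark} $g(i)$. Right multiplication by $\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)$ {\it slides} the mark by $s$ along the horocycle, and $dg=du\,ds$ is a Haar measure. Let $\iota$ be the counterclockwise rotation of $\R^2$ by $\pi/2$. Rotating through the intermediate angles gives a path from $g$ to $g\iota$ that keeps the mark fixed. Doing this twice gives a {\it fibre} of $G\to\HH$.

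For each cusp $j=1,\ldots,J$ choose a {\it chart} in which the cusp is at $\infty$ and its stabilizer is generated by $z\mapsto z+1$. Let $\V$ be the union of the $\Gamma$-orbits of the vectors that equal $e_1$ in these charts. The horoballs of $\V$ are disjoint. Define the {\it height}
$$
\htt(z)=\max_{(a,b)\in\V}\frac{\im z}{|bz-a|^2}.
$$
It is proper on $S$, its logarithm is $1$-Lipschitz, and it equals $\im z$ in a chart when $\im z\geq1$. The height of a frame is that of its mark. We put $H_k=e^{20k}$.

We use the effective equidistribution of closed horocycles (cf. \cite{Sar}, \cite{FF}, \cite{Str}). There are $l$ and $c>0$ such that, for $F\in C^l(\Gamma\backslash G)$ supported in a fixed compact set, the mean of $F$ over a closed horocycle of length $W\geq1$ differs from its Haar mean by $O(\|F\|_{C^l}W^{-c})$. Apply this to the periodization of $f(ge_1)\chi(g)$, where $\chi$ has integral one along each horocycle in the support of $f$. After smoothing $f$, we get $\kappa>0$ such that
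\begin{equation}\label{eq:equi}
\frac{\kappa}{W}\sum_{v\in\V}f(v/\sqrt W)=\int_Vf\,du+O(W^{-c}\|f\|_{Lip})
\end{equation}
for $f$ supported in a fixed compact subset of $V$. Approximating boxes and summing over dyadic ranges gives, in every chart and uniformly in intervals $I\subset[0,1)$,
\begin{equation}\label{eq:count}
\#\{v\in\V:\ t(v)\in I,\ D(v)\geq e^{-X}\}=\frac{|I|}{2\kappa}e^X+O(e^{(1-c)X}).
\end{equation}
See \cite{BNRW} for related counts.

\begin{definition}
A {\it triangle} is a triple of vectors with distinct base points in counterclockwise order, up to cyclic permutation. It is {\it $\epsilon$-pinched} if $|\log\lambda|\leq\epsilon$ on its three edges. It is {\it exact} if all three $\lambda$-lengths are $1$, that is, if it has the form $(ge_1,ge_2,ge_3)$.
\end{definition}

The {\it foot} of an edge $(u,v)$ is the point where its geodesic meets the horocycle of $u$. The {\it corner} of $(u,v,x)$ at $u$ is the horocyclic arc between the feet of $(u,v)$ and $(u,x)$. Its length is $\lambda(v,x)/(\lambda(u,v)\lambda(u,x))$. The height of a triangle is measured at its center, and the height of an edge midway between its two feet.

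A {\it chain} $\tau$ is a $\Gamma$-invariant function on triangles, supported on finitely many orbits. Its {\it size} is the sum of $|\tau|$ over the orbits. Its boundary is defined by $\partial(u,v,x)=[u,v]+[v,x]+[x,u]$, with $[v,u]=-[u,v]$, and it is a {\it cycle} if $\partial\tau=0$.

For a point $y$ on the horocycle of $u$, the {\it flux} $\Phi_\tau(u,y)$ is the sum of the coefficients of the triangles whose corner at $u$ contains $y$. It jumps by $\partial\tau(u,v)$ at the foot of $(u,v)$. Thus the flux records the partial sums of $\partial\tau$ along the horocycle.

\section{The realization of cycles}

In this section we turn a positive cycle into a cover and estimate its shear cocycle gap by gap. A {\it cusp vector} is a positive multiple of an element of $\V$.

\begin{proposition}\label{prop:glue}
Let $\tau\neq0$ be a nonnegative integral cycle of size $n$, consisting of $\epsilon$-pinched triangles whose vertices are cusp vectors. Then $S$ has a cover $X$ of area at most $\pi n$, with an ideal triangulation and horocycles whose $\lambda$-lengths lie in $[e^{-\epsilon},e^\epsilon]$. Moreover, $X$ is $(1+C\epsilon)$-bilipschitz to a cover of the modular orbifold of degree at most $3n$.
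\end{proposition}

\begin{proof}
Take $\tau(T)$ copies of each orbit $T$. No element of $\Gamma$ reverses an edge, and the orbits of $(u,v)$ and $(v,u)$ occur equally often as sides. Pair these sides and glue them by elements of $\Gamma$. The horocycles match across the edges and close up around each puncture, so the resulting surface is complete. It maps to $S$ by a local isometry, which is therefore a covering. Let $X$ be a component.

Gluing exact triangles in the same pattern gives a surface $Y$ with zero shears, which covers the modular orbifold. The shear cocycle of $X$, on a horocyclic arc from one corner to another, is the logarithm of the ratio of their lengths. All corners have length $e^{O(\epsilon)}$, so this value is $O(\epsilon)$ however many edges are crossed.

Put a vertex at $\infty$, with horocycle $\im z=1$ and corner of length $a$. Map the spike $\{0\leq x\leq a,\ y\geq2\}$ to the corresponding spike of $Y$ by $(x,y)\mapsto(x/a,y)$. This map is $e^{O(\epsilon)}$-bilipschitz, and isometric on the two sides. After its three spikes are removed, a triangle becomes a compact hexagon depending smoothly on the three $\lambda$-lengths. So it has a $(1+C\epsilon)$-bilipschitz map onto the hexagon of an exact triangle that is linear on each side. These maps fit together to give the required homeomorphism.
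\end{proof}

Corollary \ref{cor:main} follows from Theorem \ref{thm:main} and this construction. Indeed, $S$ and $R$ have covers close to $\Lambda_1\backslash\HH$ and $\Lambda_2\backslash\HH$, where $\Lambda_1,\Lambda_2<PSL_2(\Z)$ have polynomial index. We lift both maps to $(\Lambda_1\cap\Lambda_2)\backslash\HH$, whose index is at most the product, and rescale $\epsilon$.

\section{Filling the boundary of a chain}

In this section we show that a chain which is closed high in the cusps, and almost closed elsewhere, can be corrected to a cycle. The loss is a fixed power of $\epsilon$.

Fix a finite list of {\it scales} $W_a\geq\epsilon^{-k_0}$, with repetitions allowed, where $k_0$ is a large constant. Let $\U$ be the union of the sets $\V/\sqrt{W_a}$, and let $\mu(u)$ be the number of these sets that contain $u$. Put
$$
Z=\kappa^{-1}\sum_aW_a,\qquad \nu=\mu/Z .
$$
By (\ref{eq:equi}), $\nu$ is close to Lebesgue measure in the coordinates of any frame of bounded height. For a triangle $T=(u,v,x)$ write $\nu(T)=\nu(u)\nu(v)\nu(x)$. Cusp vectors outside $\U$ are called {\it extra}.

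\begin{proposition}\label{prop:fill}
Let $N$ be a positive integer, let $A=NZ$, and let $\sigma>0$. Let $\tau$ be an integral chain of $\epsilon$-pinched triangles whose vertices are cusp vectors. Assume the following.
\begin{enumerate}
\item[(F1)] Each extra vertex has constant flux. The sum of these constants over the orbits of extra vertices at the cusp $j$ does not depend on $j$.
\item[(F2)] $\partial\tau$ is supported on edges of height at most $H_3$ with ends in $\U$, and $|\partial\tau(u,v)|\leq\sigma A\nu(u)\nu(v)$.
\item[(F3)] For $u\in\U$, the flux error $\Phi_\tau(u,y)-A\nu(u)$ is at most $\sigma A\nu(u)$ in absolute value, and vanishes if $\htt(y)>H_3$.
\end{enumerate}
Then there are a positive integer $K\leq Z$ and integral chains $\tau_+\geq0$ and $\tau_0$ such that $K^3\tau+\tau_++\tau_0$ is a cycle. Their triangles have vertices in $\U$ and height at most $H_{10}$. Those of $\tau_+$ are $\epsilon$-pinched, those of $\tau_0$ are $(\epsilon/10)$-pinched, and
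$$
\tau_+(T)+|\tau_0(T)|\leq\epsilon^{-C}\sigma K^3A\,\nu(T).
$$
\end{proposition}

\begin{proof}
Let $\rho=c_0\epsilon$, where $c_0$ is a small absolute constant. Choose a $\Gamma$-invariant set $\N$ of frames, with $O(\rho^{-3})$ orbits, which is $\rho$-dense among the frames of height at most $H_9$ for a left invariant metric. We may assume that the vectors $ge_1$, $g\in\N$, have distinct base points.

We allow each $g\in\N$ as an auxiliary vertex with vector $ge_1$. It will only occur in triangles whose center is within distance $10$ of its mark. Call a triangle {\it fine} if it is $O(\rho)$-pinched, with an absolute implied constant. All choices below are made $\Gamma$-equivariantly.

\vskip .1 cm
\noindent{\it Step 1: edges with both ends in $\U$.}
Suppose $\partial\tau(u,v)>0$. Let $(v,u,x)$ be the triangle with $\lambda(u,x)=\lambda(v,x)=1$. Choose $g\in\N$ within $\rho$ of the frame that has vector $x$ and is marked at the foot of $(x,u)$. Add the triangle $(v,u,g)$ with the positive coefficient $\partial\tau(u,v)$.

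The boundary is now a combination of edges $[u,g]$ with $u\in\U$, $g\in\N$ and $\lambda=1+O(\rho)$. The $\nu$-mass of the vertices $v$ involved near any point is bounded. Hence the flux error at $u$ is still $O(\sigma A\nu(u))$, and it vanishes above height $H_4$.

\vskip .1 cm
\noindent{\it Step 2: summation by parts.}
Call $g\in\N$ a neighbor of $u$ if $\lambda(u,ge_1)=1+O(\rho)$ and the foot of $(ge_1,u)$ is within distance $3$ of the mark of $g$. We fix the constant so that the edges from Step 1 are included. List the neighbors $g_i$ of $u$ in the order of their feet on the horocycle of $u$. Below height $H_5$, consecutive feet are $O(\rho)$ apart.

Let $\phi_i$ be the flux error between the $i$th and the $(i+1)$st foot. The part of the boundary at $u$ is
$$
\sum_i\phi_i\big([u,g_i]-[u,g_{i+1}]\big).
$$
When $\phi_i\neq0$, choose $g_i'\in\N$ so that $(u,g_i,g_i')$ and $(u,g_{i+1},g_i')$ are fine, and add
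$\phi_i\big((u,g_{i+1},g'_i)-(u,g_i,g'_i)\big)$.
This removes all boundary edges at $u$ and makes its flux exactly $A\nu(u)$. The remaining boundary $z$ consists of edges between points of $\N$. Its total size is at most $\epsilon^{-C}\sigma A$.

To such an edge $[g,g']$ associate the following path $\gamma(g,g')$ of frames. Slide from $g$ to the foot, rotate by $\iota$, move a distance $O(\rho)$ along the edge to the other foot, and slide to $g'$. Orient each edge of $z$, and replace it by its path. Since $\partial z=0$, we obtain an integral $1$-cycle $\zeta$ in the compact manifold
$$
U=\Gamma\backslash\{g:\htt(g(i))\leq H_7\}.
$$

The projection of $\zeta$ to $S$ is null-homologous. To see this, truncate all triangles of our chain along their corners. The boundary of the resulting singular chain is the projection of $\zeta$, together with the closed horocycle of each cusp vector, multiplied by its constant flux. By (F1) and the definition of $\mu$, every cusp of $S$ receives the same total multiplicity. The sum of the loops around all the cusps is zero in $H_1(S;\Z)$.

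\vskip .1 cm
\noindent{\it Step 3: edges with both ends in $\N$.}
Write $x\equiv y$ if $x-y$ bounds an integral combination of at most $\epsilon^{-C}$ fine triangles with vertices in $\N$. Let $f$ be a frame. Suppose that, in the coordinates of $f$, the vertices $a,a'$ are $O(\rho)$-close to $e_1$ and the vertices $b,b'$ are $O(\rho)$-close to $e_2$. Then
\begin{equation}\label{eq:square}
[a,b]+[b,a']\equiv[a,b']+[b',a'].
\end{equation}
Indeed, if $x\in\N$ is close to $e_3$, the triangles $(a,b,x)$ and $(a',b,x)$ show that the left side is equivalent to $[x,a']-[x,a]$, and the same holds for the right side. Denote this class by $(a\to a')_f$. It is additive in the pair $(a,a')$ and does not change when $f$ moves by $O(\rho)$.

Given a path $\gamma$ of frames of bounded length, follow it by points $g_0,\ldots,g_k$ of $\N$ at spacing $O(\rho)$, and set
$$
\langle\gamma\rangle=\sum_i(g_i\to g_{i+1})_{g_i}.
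$$
By additivity, a loop of diameter $O(\rho)$ has $\langle\gamma\rangle\equiv0$. By subdivision, $\langle\gamma\rangle$ is independent of the choices and is invariant under homotopies with bounded Lipschitz constant. If $\gamma$ slides from $g\in\N$ to $f$, induction on $k$ gives $\langle\gamma\rangle\equiv(g\to g_k)_f$.

Now let $f$ be the frame at the first foot of an edge $[g,g']$, and let $a,b\in\N$ be near $f$ and $f\iota$. The formula for slides, applied at both ends, gives
$$
[g,g']-\langle\gamma(g,g')\rangle\equiv[a,b]-\langle\text{rotation from $f$ to $f\iota$}\rangle=:\beta(f).
$$
For a nearby frame with points $a',b'$, both $[a,b]+(b\to b')$ and $(a\to a')+[a',b']$ are represented by $[a,b]+[b,a']+[a',b']$. Thus $\beta(f)$ does not change, up to $\equiv$, along paths of bounded length.

Traversing an edge in both directions gives $2\beta+\langle\text{fibre}\rangle\equiv0$. Next traverse a fine triangle near $(fe_1,fe_2,fe_3)$ in the order $1,3,2,1$. Along the three paths the vector turns counterclockwise through $(1,0)$, $(1,1)$, $(0,1)$, $(-1,0)$. The map $g\mapsto ge_1$ is a homotopy equivalence from $G$ to $V$, so this loop is homotopic to one fibre. Hence $3\beta+\langle\text{fibre}\rangle\equiv0$. The two relations give
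$$
\beta\equiv0,\qquad\langle\text{fibre}\rangle\equiv0 .
$$

So each edge of $z$ is equivalent to the class of its path, and it remains to fill $\zeta$. The kernel of $H_1(U;\Z)\to H_1(S;\Z)$ is generated by the fibre, and it contains the class of $\zeta$. Fix a finite smooth triangulation of $U$, independent of $\epsilon$. Push the paths of $\zeta$ into its $1$-skeleton by homotopies with bounded Lipschitz constants that agree at common endpoints. In this fixed finite complex, the resulting cycle is a multiple of a fibre plus the boundary of an integral $2$-chain, both of size at most $C$ times the size of $z$. Subdivide the homotopies and the simplices to mesh $\rho$. We conclude that $z$ bounds an integral chain of fine triangles of size at most $\epsilon^{-C}\sigma A$, and we subtract this chain.

\vskip .1 cm
\noindent{\it Step 4: removing the auxiliary vertices.}
We now have an integral cycle with vertices among the cusp vectors and $\N$. The coefficient of each added triangle is at most $\epsilon^{-C}\sigma A\prod\nu(u)$, where the product is over its vertices in $\U$.

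By (\ref{eq:equi}), for each $g\in\N$ the set $\{u\in\U:|g^{-1}u-e_1|<\rho\}$ has $\mu$-mass at least $K=\lfloor c\rho^2Z\rfloor$. Select $K$ of its elements, counted with the multiplicity $\mu$, and let $P_g$ be their average. Then $P_g(u)\leq C\rho^{-2}\nu(u)$.

Replace each $g$ by $P_g$, multilinearly, and multiply the whole chain by $K^3$. This operation commutes with $\partial$ and gives an integral chain. The triangles of Step 1 yield $\tau_+$, and the fine triangles yield $\tau_0$. If $c_0$ is small, they are pinched as claimed. Each triangle with vertices in $\U$ arises from at most $\epsilon^{-C}$ auxiliary triangles, which gives the stated bound.
\end{proof}

\section{The sizes of horoballs}

In this section we choose the scales, and the widths of the Farey tessellations to be placed in the cusps. Their sizes have to match very closely, while the lists remain of polynomial length.

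Let $N_0$ be the measure with an atom of mass $\varphi(q)$ at $2\log q$ for each $q\geq1$, where $\varphi$ is Euler's function. For $1\leq j\leq J$, let $N_j$ have a unit atom at $-\log D(v)$ for each $v\in\V$ with $t(v)\in[0,1)$ in the $j$th chart. These measures live on $[0,\infty)$. By (\ref{eq:count}) and the classical estimate for $\sum\varphi(q)$,
$$
N_i[0,X]=c_ie^X+O(e^{(1-c)X}),\qquad c_0=3/\pi^2,\quad c_1=\cdots=c_J=1/(2\kappa).
$$
The identity $N_0*N_j=N_j*N_0$ gives a perfect match with infinite lists. The next lemma truncates it without losing positivity.

\begin{lemma}\label{lem:conv}
There is $\gamma\in(0,1)$ such that, for all large $M$, there are measures $A_0,\ldots,A_J$ on $[0,2M]$, each a sum of $O(e^{2M})$ unit atoms, with the following properties.
\begin{enumerate}
\item[(a)] $A_i=N_i$ on $[0,M]$. Hence $A_0*N_j=A_j*N_0$ on $[0,M]$.
\item[(b)] $(A_0*N_j-A_j*N_0)[0,X]=O(Me^{-\gamma M}e^X)$ for $X\leq5M$.
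\item[(c)] $\int e^{-x}dA_i=c_i(M+1/\gamma)+O(e^{-\gamma M})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\pi_i=c_i^{-1}e^{-x}N_i$ and write $\pi_i=dx+\varrho_i$ on $[0,\infty)$. Partial summation gives $\varrho_i((x,x'])=O(e^{-cx})$ for $x<x'$. For $\gamma<c/2$, let $h(x)=\gamma e^{-\gamma(x-M)}$ for $x\geq M$, and $h(x)=0$ otherwise.

The signed measure $\pi_i-\pi_i*h$ equals $\pi_i$ on $[0,M]$. On $(M,\infty)$ it equals $\varrho_i+f_i\,dx$, where
$$
f_i(x)=e^{-\gamma(x-M)}\Big(1-\gamma\int_{[0,x-M]}e^{\gamma y}\,d\varrho_i(y)\Big).
$$
The integral is bounded independently of $x$, $M$ and $\gamma$. Fix $\gamma$ so small that the last factor lies in $[1/2,2]$.

Let $a_i$ be the positive measure equal to $\pi_i$ on $[0,M]$, to $f_i\,dx$ on $(M,2M]$, and to zero beyond. Then
$$
a_i=\pi_i-\pi_i*h-r_i,
$$
where $r_i$ gives mass $O(e^{-\gamma M})$ to every interval. Since $h$ is a probability density, the total mass of $a_i$ is $M+1/\gamma+O(e^{-\gamma M})$. By commutativity,
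$$
a_0*\pi_j-a_j*\pi_0=r_j*\pi_0-r_0*\pi_j .
$$
Moreover,
$$
\int_{[0,X]}e^x\,d(r_j*\pi_0)=\frac{e^X}{c_0}\int_{[0,X]}e^{y-X}N_0[0,X-y]\,dr_j(y).
$$
The last integrand is bounded and has variation $O(1+X)$. So this expression is $O(Me^{-\gamma M}e^X)$ for $X\leq5M$, and the same holds for $r_0*\pi_j$.

Thus the measures $c_ie^xa_i$ satisfy (a), (b) and (c). Define $A_i$ by rounding their distribution functions down to integers. Nothing changes on $[0,M]$. The quantities in (b) and (c) change by $O(e^{X-M})$ and $O(e^{-M})$ respectively.
\end{proof}

Define a probability density by
$$
m(\theta)=\mathrm{const}\cdot e^{\theta}\max(0,1-4|\theta|/\epsilon).
$$
Note that $e^{-2\theta}m(\theta)=m(-\theta)$ is also a probability density.

\begin{lemma}\label{lem:lists}
Let $\eta\leq\epsilon$ be the reciprocal of an integer, and put $M=k\log(1/\eta)$ and $W=e^{4M}$. If $k$ is large enough in terms of $S$, there is a list of scales $W_a\in[e^{2M},W]$, and for each cusp $j$ a list of integer {\it widths} $w\in[e^{2M}/2,2W]$, with the following properties.
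\begin{enumerate}
\item[(a)] The lists have length at most $W^C$, and the sum of the widths at the cusp $j$ does not depend on $j$.
\item[(b)] In the $j$th chart put
$$
T_j(x)=\sum_{u\in\U,\ 0\leq t(u)<1}\mu(u)\int_{e^{2\theta}D(u)\geq x}m(-\theta)\,d\theta,\qquad
B_j(x)=\frac1\eta\sum_w\sum_{w/q^2\geq x}\varphi(q).
$$
Then $T_j(xe^{C\eta})\leq B_j(x)\leq T_j(xe^{-C\eta})$ for all $x\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Divide the distribution $m(-\theta)d\theta$ into $Q=\eta^{-2}$ consecutive intervals of equal mass. They have length at most $\eta$. Choose a point $\theta_i$ in each. For each atom $x$ of $A_0$, list the scale $We^{-x}$ exactly $Q/\eta$ times. For each atom $y$ of $A_j$ and each $i$, list the integer nearest to $We^{-y+2\theta_i}$ as a width.

In the variable $X=\log(W/x)$, the function $T_j$ is $Q/\eta$ times the distribution function of $A_0*N_j$ convolved with the law of $-2\theta$. Up to displacements of size $O(\eta)$, the function $B_j$ is obtained in the same way from $A_j*N_0$.

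These two measures agree on $[0,M]$. Since $A_0$ has an atom at $0$, the measure $A_0*N_j$ gives mass at least $c\eta e^X$ to each interval of length $\eta$ near $X\geq M$. For large $k$ this exceeds the error in Lemma \ref{lem:conv}(b). So each distribution function lies between the translates of the other by $\pm\eta$, for $X\leq5M-1$. This property survives convolution, and (b) follows.

By Lemma \ref{lem:conv}(c), the sums of the widths at different cusps differ by $O(QWe^{-\gamma M})$. Put $w_0=\lceil e^{2M}\rceil$. Every integer $\geq w_0$ is a sum of integers from $[w_0,2w_0]$. So we can equalize the sums by adding widths in this range, with total $O(QWe^{-\gamma M})$. This changes $\eta B_j$ only for $X\geq2M-2$, and there by $O(Qe^{-\gamma M}e^X)$. The change is less than the increment of $\eta T_j$ over an interval of length $\eta$, so (b) still holds.
\end{proof}

\section{The construction of the cycle}

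In this section we prove Theorem \ref{thm:main}. We construct a chain over the thick part and a chain over each cusp, and we show that they have nearly the same density where they meet.

The parameters are chosen in the following order. First $\delta$ is a large power of $\epsilon$. Then $\eta$ is the reciprocal of an integer and is comparable to a large power of $\delta$. Then $k$ is large in Lemma \ref{lem:lists}. Finally $N$ is an integer comparable to a large power of $W$. All these powers depend only on $S$. The exponents written $\epsilon^{-C}$, $\delta^{-C}$ and $W^C$ do not depend on later choices. The lists are those of Lemma \ref{lem:lists}.

\subsection{The density over the thick part}
The map
$$
(g,\theta_1,\theta_2,\theta_3)\mapsto(e^{\theta_1}ge_1,e^{\theta_2}ge_2,e^{\theta_3}ge_3)
$$
is a diffeomorphism of $G\times\R^3$ onto the counterclockwise triples. Let $\Psi$ be the Lebesgue density of the image of $dg\prod m(\theta_i)d\theta_i$. It is cyclically symmetric, and it is an $\epsilon^{-C}$-Lipschitz function of the three $\lambda$-lengths. It vanishes unless the triangle is $(\epsilon/2)$-pinched, and $\Psi\geq2$ on $(\epsilon/10)$-pinched triangles.

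For a fixed first vertex $u$, the measure $\Psi(u,v,x)\,dv\,dx$ has the following description. Choose $\theta_1$ with density $e^{-2\theta}m(\theta)=m(-\theta)$. Take the exact triangles at $e^{-\theta_1}u$, with the measure $ds$. Multiply their other two vertices by $e^{\theta_2}$ and $e^{\theta_3}$, where $\theta_2$ and $\theta_3$ have density $m$. We have
\begin{equation}\label{eq:balance}
\int\Psi(u,v,x)\,dx=\int\Psi(v,u,x)\,dx,\qquad
\iint_{y\in\text{corner at }u}\Psi(u,v,x)\,dv\,dx=1 .
\end{equation}
The first identity holds because $G$ is transitive on ordered pairs with a given $\lambda$-length. The second holds because the corner of an exact triangle has length one.

\subsection{The Farey tessellations in a cusp}
Work in the $j$th chart. A {\it sheet} consists of a width $w$ from the $j$th list and an offset $t_0\in\eta\Z\cap[0,1)$. It carries a copy of the Farey tessellation by exact triangles, with vertices $\sqrt w\,e_1$ and
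$$
r=(t_0+wp/q,\ w/q^2),\qquad\gcd(p,q)=1 .
$$
The vertices $r$ with $D(r)\geq1$, taken modulo translation by $w$, are the {\it slots} of the sheet. We retain the triangles all of whose finite vertices are slots. The total number of slots with diameter at least $x\geq1$ is $B_j(x)$.

A {\it token} is a triple $(u,\theta,\xi)$, where $u\in\U$ has a finite base point and is taken modulo integer translations. Tokens carry the measure $\mu(u)\,m(-\theta)d\theta\,b(\xi)d\xi$, where $b$ is the tent-shaped probability density on $[-\delta,\delta]$. The {\it proxy} of a token is
$$
\big(t(u)+\xi\sqrt{D(u)},\ e^{2\theta}D(u)\big).
$$
The tokens whose proxies have diameter at least $x$ have mass $T_j(x)$. Passing from $u$ to its random proxy preserves Lebesgue measure. So by (\ref{eq:count}), in any box contained in $\{1/2\leq D\leq2/\eta\}$ modulo integer translations, the mass of the proxies is $Z$ times the Lebesgue measure, up to an error $O(\eta^{10}Z)$.

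We assign a random token to each slot, independently for different slots, by the following rules.

Call a slot {\it deep} if $D(r)>1/\eta$. Couple the deep slots with tokens in decreasing order of diameter, ignoring base points. Slots of equal diameter are treated alike. Given the token, use the integer translate whose proxy has base point nearest to $t(r)$.

For the other slots, divide $\R/\Z$ into {\it columns} of width $\eta$. Each pair $(w,p/q)$ has exactly one offset that puts it in a given column. Within each column, couple the slots with the remaining proxies in decreasing order of diameter, again treating slots of equal diameter alike. Use the translate whose proxy lies in the same column of $\R$ as the slot. Finally, cut the part $D\leq H_{12}$ of each column into {\it cells} of length $\eta$ in $\log D$. If the proxy obtained lies in a cell, replace the token by an independent one whose proxy lies in the same cell.

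The assignment has the following properties.
\begin{enumerate}
\item[(P1)] If $r$ receives $(u,\theta,\xi)$, then $D(r)=e^{2\theta}D(u)(1+O(\eta))$. The base point of the proxy is within $1/2$ of $t(r)$ if $r$ is deep, and within $\eta$ otherwise. In particular $|t(u)-t(r)|\leq2\delta\sqrt{D(r)}$.
\item[(P2)] If $D(u)\geq10$, the tokens of $u$ are used with exactly their full measure. Thus $u$ is used $\mu(u)$ times in expectation.
\item[(P3)] Let $H_1\leq D(u)\leq H_{11}$, and let $k(u,\cdot)$ be the Lebesgue density of the proxy of $u$. The probability that $r$ receives $u$ is
$\nu(u)\big(k(u,r)+O(\delta^{-C}\eta)\big)$.
It is zero unless $r$ is within $O(\eta)$ of the support of $k(u,\cdot)$.
\end{enumerate}
For deep slots, (P1) is Lemma \ref{lem:lists}(b). For the others it follows from that lemma and the estimate for boxes, which shows that each column has the fraction $\eta$ of the remaining tokens up to a negligible error. Property (P2) holds because the couplings exhaust the tokens from the top down, and the replacement within a cell preserves their measure. For (P3), a cell $\mathfrak c$ has token mass $Z|\mathfrak c|(1+O(\eta))$. The tokens of $u$ in it have mass $\mu(u)\int_{\mathfrak c}k(u,\cdot)$, and $k(u,\cdot)$ is $\delta^{-C}$-Lipschitz.

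Replace every slot by the vertex that it receives, periodically with period $w$, and keep $\sqrt w\,e_1$. Adjacent slots satisfy $|t-t'|=\sqrt{DD'}$ with $D,D'\geq1$. By (P1), their difference $t-t'$ changes by a factor $1+O(\delta)$. Hence the order of the vertices is preserved, and each finite edge has $\lambda$-length $e^{\theta+\theta'}(1+O(\delta))$. An edge to $\sqrt w\,e_1$ has $\lambda$-length $e^\theta(1+O(\eta))$. So all retained triangles are $\epsilon$-pinched.

Take one period of each sheet, and keep the triangles whose center has imaginary part greater than $H_2$. Sum over the sheets, the cusps and the $\Gamma$-translates. Let $\bar\tau$ be the expectation of the resulting chain.

\subsection{The density in a cusp}

\begin{lemma}\label{lem:density}
If $T$ is an $\epsilon$-pinched triangle with vertices in $\U$ and height in $(H_2,H_{10}]$, then
$$
\bar\tau(T)=Z\nu(T)\big(\Psi(T)+O(\epsilon^{-C}\delta+\delta^{-C}\sqrt\eta)\big).
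$$
\end{lemma}

\begin{proof}
Use the chart of the horoball that contains the center of $T$. Write $T=(u_1,u_2,u_3)$, with $u_i=(t_i,D_i)$ and $t_1<t_2<t_3$. We assume $D_1\geq D_3$, the other case being symmetric. Then $D_2$ and $D_3$ are comparable to the height of $T$, so (P3) applies to $u_2$ and $u_3$. The diameter $D_1$ may be much larger.

For $r=(t,D)$ put $r(s)=(t+D/s,D/s^2)$. If $r$ is the slot $p/q$, the Farey triangles with left vertex $r$ are
$$
(r,r(s+1),r(s)),\qquad s>0,\quad s\in\alpha+\Z ,
$$
where $\alpha=\bar p/q$ and $p\bar p\equiv-1\pmod q$. Set
$$
F(t,D,s)=k(u_2,r(s+1))\,k(u_3,r(s)),\qquad I(t,D)=\int_0^\infty F(t,D,s)\,ds .
$$
On the support of $F$ we have $s\asymp\sqrt D$, and $s$ lies in an interval of bounded length. The function $F$ is $\delta^{-C}$-Lipschitz in $t$ and in $s$. Using the base point $x=t+D/(s+1)$ as the variable of integration shows that $I$ is $\delta^{-C}$-Lipschitz in $t/\sqrt{D_1}$ and $\log D$.

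The three slots of a triangle that contributes are distinct modulo $w$, so their tokens are independent. By (P2) and (P3),
\begin{equation}\label{eq:sum}
\frac{\bar\tau(T)}{Z\nu(T)}=\mathbb E\sum_{s\in\alpha+\Z}F(t,D,s)+O(\delta^{-C}\eta).
\end{equation}
Here the expectation is over the slot $r=(t,D)$ and the token $(u_1,\theta,\xi)$, conditioned on $r$ receiving $u_1$. The variables $\theta$ and $\xi$ have their original independent laws. We claim that the sum can be replaced by $I(t,D)$, with error $O(\delta^{-C}\sqrt\eta)$.

\vskip .1 cm
\noindent{\it Case 1: the slot is not deep.}
Condition also on the token, on $w$ and on $q$. Then $D$ is fixed and $t$ is fixed up to $\eta$. The numerator $p$, and hence $\bar p$, is uniformly distributed among the units modulo $q$. By inclusion and exclusion, the fractions $\bar p/q$ have discrepancy $O(q^{-1/2})$. Since $q^2\geq\eta w\geq\eta e^{2M}/2$, this is less than $\eta$, and the claim follows.

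\vskip .1 cm
\noindent{\it Case 2: the slot is deep.}
Condition on $\theta$, $w$, $p$ and $q$. Then $D$ and $\alpha$ are fixed, while $\xi$ and the offset keep their laws. Put $L=\delta\sqrt{D_1}\geq\delta/(2\sqrt\eta)$. Up to a displacement of size $\eta$, the variable $t$ is the sum of $t_1+\xi\sqrt{D_1}$ and an independent uniform variable on $[-1/2,1/2]$. The density $\omega$ of this sum is supported in an interval of length $O(L)$, and satisfies $\omega=O(1/L)$ and $\omega'=O(1/L^2)$.

Consider $\int\omega(t)F(t,D,s)\,dt$ as a function of $s$, and change the variable from $t$ to $x$. For fixed $x$, the $s$-derivative of $F$ is $O(\delta^{-C}/\sqrt D)$, and that of $t$ is $O(1)$. So this function has derivative $O(\delta^{-C}/L^2)$, and it is supported in an interval of length $O(L)$. Its variation is $O(\delta^{-C}/L)$. The variation bounds the difference between its sum over $\alpha+\Z$ and its integral, which proves the claim.

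\vskip .1 cm
In both cases, (P1) gives
$$
I(t,D)=I\big(t_1+\xi\sqrt{D_1},\,e^{2\theta}D_1\big)+O(\delta^{-C}\sqrt\eta).
$$
By the description of $\Psi$ in \S6.1, the expectation of the main term is the average of $\Psi$ over the triangles obtained by moving each $t_i$ by $\xi_i\sqrt{D_i}$, with independent $\xi_i$ of density $b$. These moves change the $\lambda$-lengths by factors $1+O(\delta)$. So the average is $\Psi(T)+O(\epsilon^{-C}\delta)$, and (\ref{eq:sum}) gives the lemma.
\end{proof}

\subsection{Integral coefficients}
We replace $N\bar\tau$ by an integral chain, keeping the exact count in (P2).

At most $W^C$ slots, orbits of vertices and orbits of triangles occur. For each sheet, consider the vector that records its triangles and the vertex given to each slot. By Carath\'eodory's theorem, the expectation of this vector is a convex combination of at most $W^C$ outcomes. Rounding the coefficients gives $N$ outcomes whose sum differs from $N$ times the expectation by at most $W^C$ in each coordinate.

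Next consider $N$ times the matrix of probabilities that a given slot receives a given vertex, with vertices taken modulo integer translations. Its row sums are $N$. Its column sums are $N\mu(u)$ when $D(u)\geq10$. By the integrality theorem for network flows, its entries can be rounded up or down to integers so that all these sums are preserved. We reach the rounded matrix by changing the vertices of at most $W^C$ slots in the chosen outcomes. Every new assignment had positive probability, so it satisfies (P1), and the triangles remain $\epsilon$-pinched.

Let $\tau'$ be the chain formed from these $N$ copies of each sheet, in the way $\bar\tau$ was formed. It is integral and nonnegative, and $|\tau'-N\bar\tau|\leq W^C$. In each chart, every $u\in\U$ with $D(u)\geq10$ is now used exactly $N\mu(u)$ times.

\subsection{The end of the proof}
Put $A=NZ$, and define
$$
\tau(T)=\begin{cases}\lfloor A\Psi(T)\nu(T)\rfloor&\text{if $T$ has height at most $H_2$},\\ \tau'(T)&\text{otherwise},\end{cases}
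$$
where $\nu$ is zero outside $\U$. Note that $\nu(T)\geq W^{-C}$ when the vertices of $T$ lie in $\U$. By Lemma \ref{lem:density} and the choice of $N$, every $\epsilon$-pinched triangle of height at most $H_{10}$ satisfies
\begin{equation}\label{eq:final}
\tau(T)=A\nu(T)\big(\Psi(T)+O(\epsilon^{-C}\delta)\big).
\end{equation}
We check the hypotheses of Proposition \ref{prop:fill}.

The extra vertices are the translates of the vectors $\sqrt w\,e_1$. One period of a sheet, summed over its integer translates, gives this vertex the constant flux $w$. So (F1) follows from Lemma \ref{lem:lists}(a).

An edge of height greater than $H_3$ occurs only in the sheets. In each of them it lies between two retained triangles of height greater than $H_2$. Hence $\partial\tau$ vanishes on it.

Let $y$ be a point of height greater than $H_3$ on the horocycle of $u\in\U$, and use the chart of the horoball containing $y$. Then $D(u)>H_3$. At each slot that receives $u$, the corners of the retained triangles form an arc passing over the top of the horocycle, whose ends have imaginary part less than $H_1$. So exactly one of these corners contains $y$, and its triangle has height greater than $H_2$. Therefore $\Phi_\tau(u,y)=N\mu(u)=A\nu(u)$.

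At heights at most $H_3$, only triangles covered by (\ref{eq:final}) contribute to the boundary and to the flux. By (\ref{eq:equi}), we may replace the sums against $\nu$ by integrals, with error $O(\epsilon^{-C}e^{-cM})$. For the flux, we first approximate the condition on the corner by Lipschitz functions. The identities (\ref{eq:balance}) then give (F2) and (F3) with $\sigma=\epsilon^{-C}\delta$.

Proposition \ref{prop:fill} yields an integral cycle $K^3\tau+\tau_++\tau_0$. On the $(\epsilon/10)$-pinched triangles with vertices in $\U$ and height at most $H_{10}$, we have $\tau\geq A\nu$ by (\ref{eq:final}). Such triangles exist by (\ref{eq:equi}), and they include the support of $\tau_0$. If $\delta$ is a large enough power of $\epsilon$, then $|\tau_0|\leq\frac12K^3A\nu$. So the cycle is nonnegative and nonzero.

Its size is at most $NW^C$, which is a fixed power of $1/\epsilon$. Proposition \ref{prop:glue} now gives Theorem \ref{thm:main} and Corollary \ref{cor:main}. \qed

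\section{Small eigenvalues and the exponent}

In this section we prove Theorem \ref{thm:lower}. The mean of a residual eigenfunction over a long closed horocycle is positive and decays slowly. On the other hand, the modular orbifold has no spectrum in $(0,1/4)$ (cf. \cite{Iw}), and this forces the same mean to be small.

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Let $\psi$ be the eigenfunction, taken to be real, and put $\lambda=s(1-s)$. By its Fourier expansion in the cusp, after scaling $\psi$ we have
\begin{equation}\label{eq:const}
\int_0^1\psi(x+iy)\,dx=y^{1-s}\qquad(y>0).
\end{equation}
Also $|\psi|+|\nabla\psi|\leq CE$, where $E=(1+\htt)^{1-s}$. The function $E$ is integrable on $S$, and $\log E$ is Lipschitz.

Let $X$ and $Y$ be covers of $S$ and $R$ that are $(1+\epsilon)$-quasiconformal. Let $n$ be the degree of $Y$ over the modular orbifold $\mathcal M$. The areas of $X$ and $Y$ are equal, so both covering degrees are comparable to $n$.

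The Douady--Earle extension \cite{DE} gives a $(1+C\epsilon)$-bilipschitz homeomorphism $F:Y\to X$. Indeed, normalize at any given point. The boundary map is then uniformly $O(\epsilon)$-close to the identity, and the implicit equation for the extension shows that its derivative at that point is $O(\epsilon)$-close to an isometry.

Lift $\psi$ to $X$, and let $f$ be the average of $\psi\circ F$ over the fibres of $Y\to\mathcal M$. Changing variables by $F$ in the weak eigenvalue equation gives
$$
\Big|\int_{\mathcal M}(\nabla f\cdot\nabla g-\lambda fg)\Big|\leq C\epsilon\|g\|_{H^1(\mathcal M)}
$$
for every $g\in H^1(\mathcal M)$. Since $\lambda$ is not in the spectrum of $\mathcal M$, we get $\|f\|_{H^1}\leq C\epsilon$. By the trace theorem,
\begin{equation}\label{eq:small}
\int_0^1f(x+i)\,dx=O(\epsilon).
\end{equation}

Put $\vartheta=\epsilon\log n$. We may assume that $\vartheta$ is small, since otherwise $n\geq e^{c/\epsilon}$. Consider a cusp of $Y$ of width $w\leq n$ over $\mathcal M$. Lift $F$, and choose the coordinate on the target so that $F(z+w)=F(z)+w$.

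For $\im z=1$, the distance from $z$ to $z+w$ is $O(\log n)$, so $F$ changes it by $O(\vartheta)$. Since $w\geq1$, it follows that $\im F(x+i)=1+O(\vartheta)$. Let $\phi(x)=\operatorname{Re}F(x+i)$. The bilipschitz bound gives $|\phi'|\leq1+C\vartheta$ and $|\phi(x+1)-\phi(x)|=1+O(\vartheta)$. The last difference is positive, by continuity and because $\phi(x+w)=\phi(x)+w$. Hence
$$
\int_x^{x+1}|\phi'-1|=O(\vartheta)\quad\text{for every }x.
$$

In the target, the line $\im z=1$ covers a closed horocycle of $S$ of length $w/w'$, where $w'\geq1$ is the degree of the cusp of $X$ over that of $S$. By (\ref{eq:const}), the mean of $\psi$ on this line is $(w/w')^{s-1}\geq n^{s-1}$. Comparing with $\int_0^w\psi(\phi(x)+i)\phi'(x)\,dx$, we obtain
$$
\int_0^w\psi(F(x+i))\,dx\geq w\,n^{s-1}-C\vartheta\int_0^wE(F(x+i))\,dx .
$$

Sum over the cusps of $Y$. The widths add up to $n$. The collars $1<\im z<2$ are disjoint in $Y$, so the last integrals add up to at most $C\int_XE\leq Cn$. Together with (\ref{eq:small}), this gives
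$$
n^{s-1}\leq C\epsilon\log n .
$$
If $n\leq\epsilon^{-1/(1-s)}$, then $\log n\leq C\log(1/\epsilon)$ and the stated bound follows. Otherwise it holds already.

It remains to find examples. Take a surface of genus two with one cusp, and pinch a separating geodesic while fixing the other Fenchel--Nielsen coordinates. The limit has two components $S'$ and $S''$, and the original cusp lies on $S'$. Test functions that are constant on each side of the collar show that the first positive eigenvalue tends to $0$. Thus $s\to1$.

Along a subsequence, the normalized eigenfunctions converge on compact sets to constants $a'$ on $S'$ and $a''$ on $S''$. A function supported in a cusp or a collar has Rayleigh quotient at least $1/4$. Applied to cutoffs of the eigenfunctions, this shows that no $L^2$ mass escapes into the thin parts. Hence $a'$ and $a''$ are not both zero, and
$$
a'\operatorname{Area}(S')+a''\operatorname{Area}(S'')=0 .
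$$
So $a'\neq0$. For all sufficiently pinched surfaces in the subsequence, the mean of the eigenfunction over the horocycle of length one is therefore not zero.
\end{proof}

\end{document}
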